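\documentclass[11pt, reqno]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ku}{Ku}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
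\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Pv}{\check{\mathbf{P}}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\tX}{\widetilde{X}}

\begin{document}

\title[Admissible subcategories of cyclic Fano hypersurfaces]{Admissible subcategories of cyclic\\[1ex] Fano hypersurfaces of index one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the admissible subcategories of the derived category of a smooth cyclic hypersurface of degree $d \geq 4$ in $\bP^d$, such as the Fermat hypersurface: a nontrivial one is generated by a line bundle or is the orthogonal of a line bundle. Hence these varieties have no phantoms, satisfy the Jordan--H\"older property, and have indecomposable Kuznetsov components. The main step applies to all smooth hypersurfaces of degree $d$ in $\bP^d$. We show that their semiorthogonal decompositions have no monodromy and at most one limit under specialization, and are therefore preserved by all automorphisms.
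\end{abstract}

\maketitle


\section{Introduction}

Let $X \subset \bP^d$ be a smooth complex hypersurface of degree $d \geq 4$. Then $\omega_X \cong \cO_X(-1)$, so $X$ is a Fano variety of index one. Every line bundle $\cL$ on $X$ is exceptional, and gives two semiorthogonal decompositions of the bounded derived category
\begin{equation}\label{standard}
\Db(X) = \langle \cL^\perp, \cL \rangle = \langle \cL(-1), \cL^\perp \rangle .
\end{equation}
We call these decompositions \emph{standard}. The categories $\cL^\perp$ are all equivalent to the Kuznetsov component $\Ku(X) = \cO_X^\perp$. We are interested in whether there are any other decompositions. This includes the questions of whether $\Ku(X)$ is indecomposable, and whether $\Db(X)$ contains a phantom, i.e.\ a nonzero admissible subcategory with vanishing Hochschild homology and Grothendieck group.

We answer these questions in every dimension when $X$ is \emph{cyclic}, which means that in suitable coordinates it has an equation $x_0^d = g(x_1,\dots,x_d)$.

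\begin{theorem}\label{main-theorem}
Let $X \subset \bP^d$ be a smooth cyclic hypersurface of degree $d \geq 4$. Every admissible subcategory of $\Db(X)$ other than $0$ and $\Db(X)$ equals $\langle \cL \rangle$ or $\cL^\perp$ for a line bundle~$\cL$.
\end{theorem}

\begin{corollary}\label{main-corollary}
Let $X$ be as in Theorem~\textup{\ref{main-theorem}}.
\begin{enumerate}
\item Every exceptional object of $\Db(X)$ is a shift of a line bundle.
\item Every nonzero admissible subcategory of $\Db(X)$ has nonzero Hochschild homology. In particular, there are no phantoms or quasiphantoms.
\item Every semiorthogonal decomposition of $\Db(X)$ into at least two nonzero components is standard. In particular, $\Ku(X)$ is semiorthogonally indecomposable, and $\Db(X)$ has the Jordan--H\"older property.
\end{enumerate}
\end{corollary}

Most of the work goes into a result that holds for all smooth hypersurfaces. Let $\bM^\circ$ be the space of equations of smooth hypersurfaces of degree $d$ in $\bP^d$. Belmans, Okawa, and Ricolfi~\cite{BOR} constructed an \'etale algebraic space $\cS \to \bM^\circ$ whose fiber over the equation of $X$ is the set of decompositions $\Db(X) = \langle \cA, \cB \rangle$. For general families such spaces have monodromy and are not separated. Here neither phenomenon occurs.

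\begin{theorem}\label{theorem-immersion}
Let $d \geq 4$. The morphism $\cS \to \bM^\circ$ restricts to an open immersion on each connected component of $\cS$. Consequently, for every smooth hypersurface $X \subset \bP^d$ of degree~$d$, every admissible subcategory of $\Db(X)$ is preserved by every automorphism of $X$.
\end{theorem}

\begin{remark}
Both theorems fail for $d = 3$, because of the lines on a cubic surface. We do not know whether Theorem~\ref{main-theorem} holds for hypersurfaces that are not cyclic. What we can say about them is Theorem~\ref{theorem-immersion} and Corollary~\ref{corollary-families}.
\end{remark}

For Fano varieties, earlier classification results of this kind concern dimension at most two. Kuleshov and Orlov~\cite{KuO} described the exceptional objects on del Pezzo surfaces. Pirozhkov~\cite{Pir} classified the admissible subcategories of $\Db(\bP^2)$ and excluded phantoms on del Pezzo surfaces. We know of no published classification of admissible subcategories for a Fano variety of dimension at least three.

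No such result can hold in general. The Jordan--H\"older property fails for some varieties~\cite{BBS, Kuz13}, and Krah's phantom on a rational surface~\cite{Krah} gives Fano varieties with phantoms in every dimension at least four, see~\cite[Problem~21]{Report}. Kuznetsov components of Fano hypersurfaces are now known to carry stability conditions~\cite{ALT}. Their indecomposability is automatic when they are connected Calabi--Yau categories, but in index one they are only fractional Calabi--Yau. For such components the question of indecomposability is raised in~\cite{PS}, in the case of cubic threefolds.

As in~\cite{Pir}, we study an admissible subcategory through the autoequivalences it induces on anticanonical divisors $D \subset X$. In our case $D$ is a Calabi--Yau hypersurface, and we do not attempt to determine its autoequivalences. We use only that they are rigid, so that they do not change when $X$ moves with $D$ fixed. We show that the autoequivalences along a pencil of divisors determine the subcategory, and that there are enough deformations fixing a divisor to rule out monodromy. For cyclic $X$ it follows that each decomposition is invariant under the covering group of $X \to \bP^{d-1}$. The volume form of the ramification divisor can belong to only one of the two components, and this forces the other one to descend to $\bP^{d-1}$.

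\subsection*{Organization of the paper}
Section~\ref{section-preliminaries} recalls facts about decompositions in families and introduces small subcategories. Section~\ref{section-twists} treats the autoequivalences of hyperplane sections. In Section~\ref{section-supports} we bound the supports of certain objects from below, and in Section~\ref{section-pencil} we use this to recover a subcategory from a pencil. Theorems~\ref{theorem-immersion} and~\ref{main-theorem} are proved in Sections~\ref{section-monodromy} and~\ref{section-proof}, and their consequences are derived in Section~\ref{section-applications}.

\subsection*{Conventions}
The base field is $\bC$ and all functors are derived. We use the same letter for a kernel $K$ and the functor $p_{2*}(K \otimes p_1^*(-))$. Morphisms and cones of functors are always taken at the level of kernels, in the standard enhancement.


\section{Preliminaries on semiorthogonal decompositions}
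\label{section-preliminaries}

\subsection{Setup and notation}
Fix $d \geq 4$ and put $m = d-1$. Let $V$ be the space of linear forms on $\bP^d$, and let $\Pv$ be the $d$-dimensional projective space of hyperplanes. The equation of a hyperplane $H$ is denoted by $h \in V$. We set $\bM = \Sym^d V$, and write $X_f$ for the hypersurface defined by $f \in \bM$. The letter $X$ always stands for a smooth hypersurface $X_f$, so that $\dim X = m \geq 3$.

A rational curve through a general point of $X$ in a given family is free, hence has anticanonical degree at least $2$. Thus no line in $X$ passes through a general point.

\subsection{Projection kernels}
Let $\Db(X) = \langle \cA, \cB \rangle$, so that $\cA = \cB^\perp$. The embeddings $\alpha$ and $\beta$ of the components have left adjoints $\alpha^*, \beta^*$ and right adjoints $\alpha^!, \beta^!$. By~\cite[Theorem~7.1]{Kuz11} the projections $\Pi = \beta\beta^!$ and $\Lambda = \alpha\alpha^*$ have kernels, which form a triangle
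\begin{equation}\label{diagonal-triangle}
\Pi \to \cO_\Delta \to \Lambda .
\end{equation}
Serre duality gives $\cA^\perp = \cB \otimes \omega_X$, and the Serre functor of $\cB$ is
\begin{equation}\label{serre}
\rS_\cB(b) = \Pi(b(-1))[m].
\end{equation}
By adjunction (see~\cite[Section~4]{Kuz09}), we have
\begin{equation}\label{hochschild}
\Ext^i_{X \times X}(\Pi, \Pi \otimes p_2^*\cO_X(-1)) \cong \HH_{m-i}(\cB).
\end{equation}

We will also use that a thick subcategory which contains a nonzero object with finite support on a smooth variety contains $\cO_x$ for each point $x$ of that support~\cite{Nee}.

\subsection{Families}
We apply the following result to the universal hypersurface.

\begin{theorem}[{\cite[Theorem~A]{BOR}}]
Let $\cX \to \bM^\circ$ be a smooth and proper morphism. There is an \'etale algebraic space $\cS \to \bM^\circ$ whose points with values in a quasi-compact semiseparated $\bM^\circ$-scheme $S$ are the $S$-linear decompositions $\Perf(\cX_S) = \langle \cA, \cB \rangle$.
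\end{theorem}

Zero components are allowed. The triangle~\eqref{diagonal-triangle} exists on $\cX_S \times_S \cX_S$, consists of perfect complexes, and commutes with base change. For $u \in \cS$ we write $f_u, X_u, \cA_u, \cB_u, \Pi_u$ for the associated data.

The space $\cS$ is smooth, so its connected components are irreducible. The action of $\GL(V)$ on the universal hypersurface induces an action on $\cS$, which preserves each component. Finally, the mutation
\begin{equation}\label{mutation}
\langle \cA, \cB \rangle \mapsto \langle \cB \otimes \omega, \cA \rangle
\end{equation}
is an automorphism of $\cS$ over $\bM^\circ$.

\subsection{Small subcategories}

\begin{definition}
An admissible subcategory $\cB \subset \Db(X)$ is \emph{small} if $\HH_i(\cB) = 0$ for $i \neq 0$.
\end{definition}

\begin{lemma}\label{lemma-small}
Let $U$ be a connected component of $\cS$. Then either $\cB_u$ is small for all $u \in U$, or $\cA_u$ is small for all $u \in U$.
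\end{lemma}

\begin{proof}
The kernel $\Pi_u$ acts on $H^*(X_u,\bC)$ by an idempotent $e_u$, which is locally constant in $u$. Since $U$ is \'etale over $\bM^\circ$, it commutes with a subgroup of finite index in the monodromy group.

Write $H^*(X_u,\bC) = H_{\mathrm{amb}} \oplus H_{\mathrm{prim}}$, where $H_{\mathrm{amb}}$ is spanned by the powers of the hyperplane class. Monodromy is trivial on $H_{\mathrm{amb}}$, and its Zariski closure on $H_{\mathrm{prim}}$ contains the symplectic or special orthogonal group~\cite{Bea}, \cite[\S 4.4]{Del}. Hence a subgroup of finite index acts irreducibly and nontrivially on $H_{\mathrm{prim}}$. By Schur's lemma, $e_u$ preserves both summands and acts on $H_{\mathrm{prim}}$ by $0$ or by $1$, independently of $u$.

Under the Hochschild--Kostant--Rosenberg isomorphism, $\HH_*(\cB_u)$ and $\HH_*(\cA_u)$ correspond to the images of $e_u$ and $1 - e_u$, by~\cite{Kuz09} and~\cite[Theorem~1.2]{MS}. One of these images lies in $H_{\mathrm{amb}}$, hence in Hochschild degree $0$.
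\end{proof}

In view of~\eqref{mutation}, we will always be able to assume that $\cB$ is the small component.


\section{Twists on hyperplane sections}
\label{section-twists}

\subsection{The twist functor}
Let $S$ be a variety with a morphism to $\cS \times \Pv$. This gives a family $\cX \to S$ with a decomposition $\langle \cA, \cB \rangle$, and a flat family of hyperplane sections $i \colon \cD \to \cX$. Locally over $S$ we have $\cO(-\cD) \cong \omega_{\cX/S}$. Define the \emph{twist}
\begin{equation*}
\cT = \Cone(i^* \Pi i_* \to \id) = \Cone(\Pi|_{\cD \times_S \cD} \to \cO_{\Delta_\cD}).
\end{equation*}
It is an $S$-perfect complex on $\cD \times_S \cD$, and its formation commutes with base change. Its fiber at a point $(u,H)$ is denoted by $T_{u,H}$, or by $T_H$ when $u$ is understood.

The next lemma is a case of a known factorization of spherical twists~\cite{AA, HLS}. We recall the argument, since our hyperplane sections may be singular.

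\begin{lemma}\label{lemma-invertible}
The kernel $\cT$ is invertible under convolution.
\end{lemma}

\begin{proof}
Set $\Pi_1 = \alpha\alpha^!$ and $\cT_1 = \Cone(i^*\Pi_1 i_* \to \id)$. The composition $\cT_1 \cT$ is the totalization of
\begin{equation*}
i^*\Pi_1 i_* i^* \Pi i_* \to i^*\Pi_1 i_* \oplus i^*\Pi i_* \to \id .
\end{equation*}
The cone of the unit $\id \to i_*i^*$ is the tensor product with $\cO(-\cD)[1]$, and $\Pi_1$ annihilates $\cB \otimes \omega$. So we may replace the first term by $i^*\Pi_1\Pi i_*$. On the other hand, the totalization of $\Pi_1\Pi \to \Pi_1 \oplus \Pi \to \id$ is $\Cone(\Pi_1 \to \id) \circ \Lambda = 0$. Therefore
\begin{equation*}
\cT_1\cT \cong \Cone(i^*i_* \to \id) \cong (-) \otimes \cO_\cD(-\cD)[2],
\end{equation*}
and $\cT$ has a left inverse. The same argument for $\langle \cB, {}^\perp\cB \rangle$ gives a right inverse.
\end{proof}

\subsection{Rigidity}
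We call a hyperplane section $D \subset X$ \emph{mild} if it is smooth or has a single ordinary double point. This is an open condition. By the existence of Lefschetz pencils, it holds outside a closed subset of codimension at least $2$ in $\Pv$.

\begin{lemma}\label{lemma-rigid}
Let $\cD \to S$ be a family of mild hyperplane sections, and let $\cT, \cT'$ be $S$-perfect complexes on $\cD \times_S \cD$ whose fibers are invertible kernels. Then the set of $s \in S$ such that $\cT_s \cong \cT'_s$ is open. If it is all of $S$, then $\cT'$ is the tensor product of $\cT$ with a line bundle on~$S$.
\end{lemma}

\begin{proof}
Let $D$ be a fiber. We have $H^1(D,\cO_D) = 0$, so the identity component of the automorphism group of $D$ is linear. Since $D$ has canonical singularities and trivial canonical class, it is not uniruled, so this component is trivial. Hence $D$ has no nonzero vector fields. For an invertible kernel $T$ we obtain
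\begin{equation*}
\Ext^{\leq 1}_{D \times D}(T,T) \cong \Ext^{\leq 1}_{D \times D}(\cO_\Delta,\cO_\Delta) = \bC \cdot \id .
\end{equation*}
By~\cite[Theorem~4.2.1 and Corollary~4.3.3]{Lie}, the simple $S$-perfect complexes on $\cD \times_S \cD$ without negative self-extensions form a $\mathbf{G}_m$-gerbe over an algebraic space locally of finite type over $S$. The complexes $\cT$ and $\cT'$ define sections of this space. Along them it is unramified over $S$, as $\Ext^1$ vanishes. So the equalizer of the two sections is an open subscheme of $S$, and over it the complexes differ by a line bundle.
\end{proof}

\subsection{Leaves}
Fix a hyperplane $H$. The section $X_f \cap H$ does not change when $f$ moves in a translate of the subspace
\begin{equation*}
\bM_H = h \cdot \Sym^{d-1}V \subset \bM .
\end{equation*}
If $W$ is a variety \'etale over $\bM^\circ$, an \emph{$H$-leaf} in $W$ is a connected component of the preimage of such a translate. Leaves are smooth, hence irreducible.

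\begin{corollary}\label{corollary-leaves}
Let $W \to \cS$ be \'etale. If $w$ and $w'$ lie on the same $H$-leaf and $X_w \cap H$ is mild, then $T_{w,H} \cong T_{w',H}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemma-rigid} over the leaf, with $\cT'$ constant. It shows that the isomorphism classes of the twists partition the leaf into open subsets.
\end{proof}


\section{Supports of objects in small subcategories}
\label{section-supports}

In this section we prove the following estimate.

\begin{proposition}\label{proposition-support}
Let $\cB \subset \Db(X)$ be small and nonzero. Then $\dim \Supp \Pi(\cO_x) \geq 2$ for every $x \in X$. In particular, neither $\cB$ nor $\cB^\perp$ contains a nonzero object with finite support.
\end{proposition}

\subsection{Deformation along a leaf}
Let $X = X_f$ and $D = X \cap H$, and choose $g \in \Sym^{d-1}V$. Set $R = \bC[[t]]$ and $R_n = R/t^{n+1}$, and consider the family
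\begin{equation*}
\cX = \{ f + thg = 0 \} \subset \bP^d_R .
\end{equation*}
It contains the constant family $D_R$. We show that a small subcategory stays constant, as an abstract category, along $\cX$.

\begin{lemma}\label{lemma-constant}
Let $\cB \subset \Db(X)$ be small. There is a perfect complex $\widetilde{\Pi}$ on $X \times \cX$ extending~$\Pi$, whose restriction to $X \times D_{R_n}$ is isomorphic to $\Pi|_{X \times D} \otimes R_n$ for every $n$. The associated functor
\begin{equation*}
\Phi \colon \cB_R \to \Perf(\cX)
\end{equation*}
is fully faithful, and its image is the right component of an $R$-linear decomposition with closed fiber $\langle \cB^\perp, \cB \rangle$.
\end{lemma}

\begin{proof}
Suppose the complex has been constructed over $R_n$, together with a trivialization along $D$. We patch it with $\Pi|_{X \times D} \otimes R_{n+1}$ to obtain a perfect complex on the closed subscheme
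\begin{equation*}
X \times (\cX_{R_n} \cup D_{R_{n+1}}) \subset X \times \cX_{R_{n+1}} .
\end{equation*}
The ideal of this subscheme is generated by $t^{n+1}h$. It has square zero and is isomorphic to the sheaf $p_2^*\cO_X(-1)$ on $X \times X$. The obstruction to extending the complex therefore lies in $\Ext^2(\Pi, \Pi \otimes p_2^*\cO_X(-1))$, see~\cite{HT}. By~\eqref{hochschild} this group is $\HH_{m-2}(\cB)$, which vanishes because $m \geq 3$. The resulting formal complex is algebraizable by~\cite[Section~3.6]{Lie}.

The functor $\Phi$ has a right adjoint that commutes with base change, since both families are smooth and proper. The cone of the unit of the adjunction vanishes on the closed fiber, so it vanishes. Thus $\Phi$ is fully faithful with right admissible image.
\end{proof}

\begin{lemma}\label{lemma-full-support}
Let $U$ be a component of $\cS$ on which $\cB_u$ is small. Then either $\cB_u = 0$ for all $u \in U$, or $\Pi_u(\cO_x) \neq 0$ for all $u \in U$ and $x \in X_u$.
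\end{lemma}

\begin{proof}
We have $\Pi_u(\cO_x) \neq 0$ exactly when $x$ lies in the support of some object $b \in \cB_u$. Such pairs $(u,x)$ form a closed $\GL(V)$-invariant subset $\cZ$ of the universal hypersurface $\cX_U$, namely the second projection of the support of the universal kernel.

Suppose $\cZ$ is nonempty. Let $(u,x)$ be a smooth point of it, and choose $b$ as above. Apply Lemma~\ref{lemma-constant} to a hyperplane $H$ through $x$ and any $g$. The restriction of $\Phi(b_R)$ to the constant section $x$ is a perfect complex over $R$ whose reduction to each $R_n$ is $b|_x \otimes R_n$. So it is nonzero at the generic point, and the corresponding arc in $\cX_U$ lies in $\cZ$.

Hence the tangent space of $\cZ$ contains the vectors $(hg,0)$ with $h(x) = 0$. These span the tangent space of the fiber of $\cX_U \to \bP^d$. Since $\GL(V)$ is transitive on $\bP^d$, we get $\dim \cZ = \dim \cX_U$. As $\cX_U$ is irreducible, $\cZ = \cX_U$.
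\end{proof}

\begin{lemma}\label{lemma-no-points}
A small subcategory $\cB \subset \Db(X)$ contains no skyscraper sheaf.
\end{lemma}

\begin{proof}
The set of $x$ with $\cO_x \in \cB$ is open. Assume it is nonempty. The products $hg$ span $\bM$, so we can choose one that is not tangent to the $\GL(V)$-orbit of $f$. Apply Lemma~\ref{lemma-constant} to it.

A deformation of a skyscraper sheaf is a skyscraper sheaf. So over a nonempty open subset of $X_R$, the kernel $\widetilde{\Pi}$ is a line bundle on the graph of a morphism to $\cX$. Over an algebraic closure $K$ of $\bC((t))$ we get a rational map $\varphi \colon X_K \dashrightarrow \cX_K$ with $\Phi(\cO_x) \cong \cO_{\varphi(x)}$ for general $x$. It is generically injective because $\Phi$ is fully faithful, hence it is birational.

Smooth hypersurfaces of degree $d \geq 4$ in $\bP^d$ are birationally superrigid~\cite{dF, Kol}. In particular, a birational map between two of them is an isomorphism, and so a projective equivalence. Thus the generic point of the line $f + thg$ lies in the orbit of $f$, contrary to the choice of $hg$.
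\end{proof}

\subsection{Proof of Proposition~\ref{proposition-support}}
Let $U$ be the component of $\cS$ containing $\langle \cB^\perp, \cB \rangle$. The pairs $(u,x)$ with $\dim \Supp \Pi_u(\cO_x) \leq 1$ form an open subset of $\cX_U$. Suppose it is nonempty. By Lemmas~\ref{lemma-small} and~\ref{lemma-full-support} we may then assume that $X$ is very general, and that $\Pi(\cO_x)$ is nonzero with support of dimension at most $1$ for general $x \in X$.

Let $D = X \cap H$ be a very general hyperplane section. For general $x \in D$, the first term of the triangle
\begin{equation}\label{point-triangle}
\Pi(\cO_x)|_D \to \cO_x \to T_H(\cO_x)
\end{equation}
has finite support, and hence so does the last. Since $T_H$ is an autoequivalence, it follows from~\cite[Lemma~4.5 and Corollary~6.14]{Huy} that $T_H(\cO_x)$ is a shift of $\cO_{\psi(x)}$, for a birational automorphism $\psi$ of $D$.

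Now $D$ has trivial canonical class and its Picard group is generated by $\cO_D(1)$. So $\psi$ is an isomorphism in codimension one and is linear. By~\cite{MM} it is the identity. We conclude that for general $x$, a general hyperplane through $x$ meets $\Supp \Pi(\cO_x)$ in no point other than~$x$. The only irreducible curves with this property are lines through $x$, and $X$ contains none. Hence $\Pi(\cO_x)$ has finite support.

We finish with an argument of Kawatani and Okawa~\cite{KaO}. The object $\Lambda(\cO_x)$ also has finite support, so it is unchanged by tensoring with $\omega_X$. Serre duality and semiorthogonality then give $\Hom(\Lambda(\cO_x), \Pi(\cO_x)[1]) = 0$. Thus $\Pi(\cO_x)$ is a nonzero direct summand of $\cO_x$, which contradicts Lemma~\ref{lemma-no-points}.

For the last assertion of the proposition, note that a nonzero object with finite support in $\cB$ or $\cB^\perp$ would give a point $x$ with $\Pi(\cO_x) = \cO_x$ or $\Pi(\cO_x) = 0$. \qed


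\section{Reconstruction from a pencil}
\label{section-pencil}

\begin{proposition}\label{proposition-pencil}
Let $\cB, \cB' \subset \Db(X)$ be small and nonzero, with twists $T_H$ and $T'_H$. If $T_H \cong T'_H$ for all $H$ outside a closed subset of codimension at least $2$ in $\Pv$, then $\cB = \cB'$.
\end{proposition}

\begin{proof}
Let $L \subset \Pv$ be a general line. For every $H \in L$ the section $X \cap H$ is mild and $T_H \cong T'_H$. Let $Z \subset X$ be the base locus of the pencil, and let $i \colon \tX \to X \times L$ be its total space. The projection $p \colon \tX \to X$ is the blowup of $Z$, with exceptional divisor $Z \times L$. By Lemma~\ref{lemma-rigid}, the twists over $L$ satisfy $\cT' \cong \cT \otimes \cO_L(k)$ for some integer $k$.

\medskip \noindent
\textbf{Step 1.} We show that $k = 0$. We may assume that $L$ is a general pencil of hyperplanes through a general point $z \in X$. By Proposition~\ref{proposition-support}, the support of $\Pi(\cO_z)$ contains a surface. This surface is not a cone with vertex $z$, so its projection from $z$ is again a surface. Hence it meets $Z$ in a point $z' \neq z$.

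The curve $\{(z,z')\} \times L \subset \tX \times_L \tX$ is disjoint from the diagonal. The restrictions of $\cT$ and $\cT'$ to it are
\begin{equation*}
\Pi|_{(z,z')} \otimes \cO_L[1] \qquad \text{and} \qquad \Pi'|_{(z,z')} \otimes \cO_L[1].
\end{equation*}
The first of these is nonzero, so $k = 0$.

\medskip \noindent
\textbf{Step 2.} We compare the projections along $Z$. For $F \in \Db(X)$, the object $i_*p^*F$ is the cone of a morphism $F(-1) \boxtimes \cO_L(-1) \to F \boxtimes \cO_L$. Substituting this into the definition of~$\cT$, we get a triangle
\begin{equation}\label{pencil-triangle}
p^*\Lambda(F) \to \cT(p^*F) \to p^*\Pi(F(-1)) \otimes \cO_L(-1)[2].
\end{equation}
Its restriction to $Z \times L$ is the decomposition triangle of the middle term with respect to
\begin{equation*}
\Db(Z \times L) = \langle \Db(Z) \boxtimes \cO_L(-1), \Db(Z) \boxtimes \cO_L \rangle .
\end{equation*}
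Since $\cT \cong \cT'$, we deduce that $\Lambda(F)|_Z \cong \Lambda'(F)|_Z$. In particular,
\begin{equation}\label{disjoint}
\Supp \Lambda(b') \cap Z = \varnothing \qquad \text{for all } b' \in \cB' .
\end{equation}
As $Z$ is an ample divisor in each member of the pencil, such a support meets each member in a finite set.

\medskip \noindent
\textbf{Step 3.} Consider the autoequivalence $\Psi = \cT \otimes \cO_L(1)$ of $\Db(\tX)$. By~\eqref{pencil-triangle} and~\eqref{serre},
\begin{equation*}
\Psi(p^*b) \cong p^*\rS_\cB(b)[2-m] \qquad \text{for } b \in \cB .
\end{equation*}
So $\Psi$ maps $p^*\cB$ onto itself, and therefore preserves its right orthogonal. Since $\cT \cong \cT'$, it also maps $p^*\cB'$ onto itself.

Let $b' \in \cB'$, and write $\Psi(p^*b') \cong p^*b''$ with $b'' \in \cB'$. The functor $p^*$ is fully faithful, so the components of $p^*b'$ and $p^*b''$ in $(p^*\cB)^\perp$ are $p^*\Lambda(b')$ and $p^*\Lambda(b'')$. Hence
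\begin{equation}\label{psi-components}
\Psi(p^*\Lambda(b')) \cong p^*\Lambda(b'').
\end{equation}

Suppose $\Lambda(b') \neq 0$. By Proposition~\ref{proposition-support} its support is infinite, so it meets a smooth member $D = X \cap H$ of the pencil in some point $x$. By~\eqref{disjoint} and~\eqref{psi-components}, the object $\Lambda(b')|_D$ and its image under $T_H$ both have finite support. The thick subcategory generated by $\Lambda(b')|_D$ contains $\cO_x$, so $T_H(\cO_x)$ has finite support. By~\eqref{point-triangle} the same is true of $\Pi(\cO_x)|_D$. Then $\dim \Supp \Pi(\cO_x) \leq 1$, which contradicts Proposition~\ref{proposition-support}.

Thus $\Lambda(b') = 0$, that is, $\cB' \subset \cB$. The other inclusion follows by symmetry.
\end{proof}


\section{Monodromy and specialization}
\label{section-monodromy}

Here we prove Theorem~\ref{theorem-immersion}. Let $U$ be a connected component of $\cS$. By Lemma~\ref{lemma-small} and~\eqref{mutation} we may assume that $\cB_u$ is small for all $u \in U$. If all the $\cB_u$ are zero, then $U = \bM^\circ$. So by Lemma~\ref{lemma-full-support} we may assume that they are all nonzero.

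\subsection{The locus of disagreement}
Let $W$ be a variety \'etale over $\bM^\circ$, with two morphisms $W \to U$ over $\bM^\circ$. They define families $\cB_w$ and $\cB'_w$. Consider the set
\begin{equation*}
I = \{ (w,H) \in W \times \Pv \mid X_w \cap H \text{ is mild and } T_{w,H} \not\cong T'_{w,H} \},
\end{equation*}
which is locally closed by Lemma~\ref{lemma-rigid}. Corollary~\ref{corollary-leaves} and Proposition~\ref{proposition-pencil} give it the following two properties.
\begin{enumerate}
\item[(a)] If $(w,H) \in I$, then $(w',H) \in I$ for every $w'$ on the $H$-leaf through $w$.
\item[(b)] The fiber $I_w$ is empty if $\cB_w = \cB'_w$, and has dimension at least $d-1$ otherwise.
\end{enumerate}
Since leaves are irreducible, each irreducible component of $I$ contains the leaf through its general point. We combine these properties with an elementary lemma.

\begin{lemma}\label{lemma-conormal}
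Let $f \in \bM$, and let $\xi$ be a nonzero linear form on $\bM$ that vanishes on the tangent space at $f$ of the $\GL(V)$-orbit. Suppose that $\xi(\bM_H) = 0$ for all $H$ in a subvariety $\Gamma \subset \Pv$ of dimension at least $d-1$. Then $X_f$ has a singular point $x$ that lies on every $H \in \Gamma$.
\end{lemma}

\begin{proof}
The forms $h$ with $\xi(h \cdot \Sym^{d-1}V) = 0$ make up a proper subspace of $V$. By assumption it has codimension one, so it consists of the forms vanishing at a point $x$. Then $\xi$ is a multiple of evaluation at $x$. The tangent space of the orbit is spanned by the products $x_i \, \partial f/\partial x_j$, so all partial derivatives of $f$ vanish at $x$.
\end{proof}

\subsection{Absence of monodromy}

\begin{proposition}\label{proposition-birational}
The morphism $U \to \bM^\circ$ is birational.
\end{proposition}

\begin{proof}
Let $N$ be the normalization of $\bM$ in a Galois closure of $\bC(U)/\bC(\bM)$. Choose a dense open subset $\bM_1 \subset \bM^\circ$ whose preimage $W \subset N$ is \'etale over it and maps to $U$. The affine space $\bM$ is simply connected. So by purity of the branch locus, the Galois group is generated by the inertia groups of the prime divisors of $N$.

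Let $\gamma \neq 1$ belong to the inertia group of a prime divisor $\widetilde{E} \subset N$, lying over $E \subset \bM$. We must show that $\gamma$ fixes $\bC(U)$. Suppose it does not. The equalizer of the two morphisms $W \to U$ is open, so it is empty. Thus $\cB_w$ differs from $\cB'_w = \cB_{\gamma w}$ for all $w \in W$.

By~(b), some component of $I$ dominates $W$ with fibers of dimension at least $d-1$. Let $J \subset N \times \Pv$ be its closure. All fibers of $J \to N$ have dimension at least $d-1$. Let $w_0$ be a general point of $\widetilde{E}$, and let $f_0 \in E$ be its image.

\medskip \noindent
\textbf{Step 1.} We claim that $\bM_{H_0}$ is tangent to $E$ at $f_0$ for every $H_0 \in J_{w_0}$.

Otherwise there is a $g \in \Sym^{d-1}V$ such that $h_0g$ is transverse to $E$ at $f_0$. In a small analytic neighborhood of $f_0$, the complement of $\bM_1$ is the smooth divisor $E$. Near $w_0$, the map $N \to \bM$ extracts a root of a local equation of $E$, and $\gamma$ multiplies this root by a root of unity.

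Choose $(w,H) \in I$ close to $(w_0,H_0)$. The line $f_w + \bC \cdot hg$ meets $E$ transversally near $f_0$. So its preimage near $w_0$ is a disc, which contains both $w$ and $\gamma w$, and all of this disc except its center lies in $W$. Hence $w$ and $\gamma w$ are on the same $H$-leaf. Corollary~\ref{corollary-leaves} gives $T_{w,H} \cong T_{\gamma w,H}$, contradicting $(w,H) \in I$.

\medskip \noindent
\textbf{Step 2.} The connected group $\GL(V)$ acts on $U$, so it preserves each of the finitely many prime divisors of $\bM$ over which $\bC(U)$ ramifies. In particular it preserves $E$. By Step~1 we can apply Lemma~\ref{lemma-conormal} to a conormal vector of $E$ at $f_0$, and we find that $X_{f_0}$ is singular.

So $E$ is the discriminant, and the only singularity of $X_{f_0}$ is an ordinary double point $x$. By the lemma and the bound on the dimension of the fiber,
\begin{equation}\label{special-fiber}
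J_{w_0} = \{ H \in \Pv \mid x \in H \}.
\end{equation}
In particular $J$ is a divisor in $N \times \Pv$.

\medskip \noindent
\textbf{Step 3.} Let $J' \subset \bM \times \Pv$ be the image of $J$. It is a prime divisor, and by~(a) it is stable under the translations $(f,H) \mapsto (f + hg,H)$. By~\eqref{special-fiber} it contains every pair $(f,H)$ such that $X_f$ is singular at a point of $H$. Any pair for which $X_f \cap H$ is singular is a translate of such a pair. Hence $J'$ is the divisor of singular hyperplane sections.

For general $w$, the fiber $J_w$ is therefore contained in the projective dual of $X_w$. The dual is irreducible of dimension $d-1$, so they are equal. Passing to the limit, we see that $J_{w_0}$ contains the tangent hyperplanes of $X_{f_0}$ at all of its smooth points.

By~\eqref{special-fiber} all these hyperplanes pass through $x$. So the derivative of $f_0$ in the direction $x$ vanishes on $X_{f_0}$, and it is zero because it has degree $d-1$. Then $X_{f_0}$ is a cone with vertex $x$, and has multiplicity $d > 2$ there. This is a contradiction.
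\end{proof}

\subsection{Proof of Theorem~\ref{theorem-immersion}}
Since $U \to \bM^\circ$ is \'etale, it is enough to show that it is injective on closed points. If it is not, there is an irreducible variety $W$, \'etale over $U \times_{\bM^\circ} U$, such that the closed subset
\begin{equation*}
\Sigma = \{ w \in W \mid \cB_w \neq \cB'_w \}
\end{equation*}
is nonempty. By Proposition~\ref{proposition-birational} we have $\Sigma \neq W$. Let $w$ be a general point of a component $\Sigma_0$ of $\Sigma$. We identify $T_wW$ with $\bM$ and choose a nonzero linear form $\xi$ vanishing on $T_w\Sigma_0$.

The diagonal of $U \times_{\bM^\circ} U$ is $\GL(V)$-invariant, so $T_w\Sigma_0$ contains the tangent space of the orbit of $f_w$. By~(b), some component $I_0$ of $I$ dominates $\Sigma_0$ with fibers of dimension at least $d-1$. For general $(w,H) \in I_0$, the $H$-leaf through $w$ lies in $\Sigma_0$, so $\xi(\bM_H) = 0$. Lemma~\ref{lemma-conormal} now says that $X_w$ is singular, which is absurd. Hence $U \to \bM^\circ$ is an open immersion.

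Finally, every automorphism of $X_f$ is induced by an element of $\GL(V)$ that fixes $f$. This element preserves each component of $\cS$, and each component has at most one point over $f$. So it preserves every decomposition of $\Db(X_f)$. \qed


\section{Proof of the classification}
\label{section-proof}

\subsection{Setup}
Now let $X = \{ x_0^d = g(x_1,\dots,x_d) \}$ be smooth. Let $q \colon X \to \bP^{m}$ be the projection to the last $d$ coordinates. It is a cyclic cover with group $G \cong \mathbf{Z}/d$. Fix a generator $\sigma \in G$ and a faithful character $\chi$. The fixed locus of $\sigma$ is the smooth hyperplane section $D = \{x_0 = 0\}$, whose embedding we denote by $j \colon D \to X$.

By~\cite[Theorem~4.1]{KP}, which is a case of~\cite[Theorem~1.6]{IU}, the equivariant derived category has a decomposition
\begin{equation}\label{equivariant-sod}
\Db(X)^G = \langle j_*\Db(D) \otimes \chi, \dots, j_*\Db(D) \otimes \chi^{d-1}, q^*\Db(\bP^m) \rangle .
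\end{equation}
By adjunction, it has the following consequence. If $F \in \Db(X)^G$ and $G$ acts on $j^*F$ through a single character $\chi^k$, then $F \cong q^*E \otimes \chi^k$ for some $E \in \Db(\bP^m)$.

Let $\Db(X) = \langle \cA, \cB \rangle$ be a decomposition with both components nonzero. By Theorem~\ref{theorem-immersion}, both are preserved by $\sigma^*$. By Lemma~\ref{lemma-small}, the mutation~\eqref{mutation}, and Proposition~\ref{proposition-support}, neither contains a nonzero object with finite support.

\subsection{Lifting from the ramification divisor}
Since $\sigma \circ j = j$, there is a canonical isomorphism $j^* \cong j^*\sigma^*$. We lift it to $X$ on one of the two components.

\begin{lemma}\label{lemma-lift}
For $\cC = \cA$ or for $\cC = \cB$, there is a morphism of exact functors $\phi \colon \id_\cC \to \sigma^*|_\cC$ such that $j^*\phi$ is the canonical isomorphism.
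\end{lemma}

\begin{proof}
Set $\Theta = \sigma^*(-) \otimes \omega_X[1]$. Since $\omega_X \cong \cO_X(-D)$, there is a triangle $\sigma^* \to j_*j^*\sigma^* \to \Theta$. The obstruction to the lifting is the composition
\begin{equation*}
\theta \colon \id \to j_*j^* \cong j_*j^*\sigma^* \to \Theta .
\end{equation*}

We first compute $\Hom(\id,\Theta)$. The graph $\Gamma_\sigma$ meets the diagonal cleanly along $D$, with excess bundle the tangent bundle of $D$. So the lowest cohomology sheaf of $\Delta^*\cO_{\Gamma_\sigma}$ is $\omega_D$, in degree $1-m$. Grothendieck duality for $\Delta$ gives
\begin{equation}\label{one-dimensional}
\Hom(\id,\Theta) \cong H^{1-m}(X, \Delta^*\cO_{\Gamma_\sigma}) \cong H^0(D,\omega_D) \cong \bC .
\end{equation}

Next we split this space, as in the proof of additivity of Hochschild homology~\cite{Kuz09}. The right adjoint of $\Lambda$ is $\alpha\alpha^!$. We have $\Pi \circ \alpha\alpha^! = 0$, and also $\alpha\alpha^! \circ \Theta\Pi = 0$ because $\Theta(\cB) = \cB \otimes \omega_X = \cA^\perp$. By adjunction,
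\begin{equation*}
\Ext^*(\Pi, \Theta\Lambda) = 0 \qquad \text{and} \qquad \Ext^*(\Lambda, \Theta\Pi) = 0 .
\end{equation*}
Applying~\eqref{diagonal-triangle} in both arguments, we get a long exact sequence
\begin{equation*}
\cdots \to \Ext^i(\Pi,\Theta\Pi) \to \Ext^i(\id,\Theta) \to \Ext^i(\Lambda,\Theta\Lambda) \to \cdots
\end{equation*}
It is split by the map $\Ext^i(\id,\Theta) \to \Ext^i(\Pi,\Theta) \cong \Ext^i(\Pi,\Theta\Pi)$.

By~\eqref{one-dimensional}, one of the spaces $\Hom(\Pi,\Theta\Pi)$ and $\Hom(\Lambda,\Theta\Lambda)$ is therefore zero. Let $P$ be the corresponding projection and let $\cC$ be its image. Then $\theta P = 0$, so the morphism $P \to j_*j^*\sigma^*P$ lifts to a morphism $P \to \sigma^*P$. Its restriction to $\cC$ is the required $\phi$.
\end{proof}

\subsection{Descent}
Fix $\cC$ and $\phi$ as in Lemma~\ref{lemma-lift}, and consider the thick subcategory
\begin{equation*}
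\cC_0 = \{ E \in \Db(\bP^m) \mid q^*E \in \cC \}.
\end{equation*}

\begin{lemma}\label{lemma-descent}
Every object of $\cC$ is a direct summand of $q^*E$ for some $E \in \cC_0$.
\end{lemma}

\begin{proof}
An object $c \in \cC$ is a summand of $F = \bigoplus_{k=0}^{d-1} (\sigma^k)^*c \in \cC$, which has a $G$-linearization. Composing $\phi_F$ with the linearization, we get an endomorphism of $F$ whose restriction to $D$ is the action of a generator of $G$ on $j^*F$. After averaging over $G$ it becomes an endomorphism in $\Db(X)^G$, with the same restriction.

Decompose $F$ into the generalized eigenobjects of this endomorphism. On the restriction of each of them to $D$, the group $G$ acts through a single character. By~\eqref{equivariant-sod}, each of them is a pullback from $\bP^m$ once we forget the linearization.
\end{proof}

\begin{lemma}\label{lemma-vanishing}
If $E, E' \in \cC_0$, then $\Ext^*(E, E'(-k)) = 0$ for $1 \leq k \leq m$.
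\end{lemma}

\begin{proof}
Using $\sigma^*q^* \cong q^*$, we regard $\phi_{q^*E}$ as an endomorphism $\phi_E$ of $q^*E$. It restricts to the identity on $D$. A generalized eigenobject of $\phi_E$ with eigenvalue different from $1$ thus restricts to zero on the ample divisor $D$. It has finite support and lies in $\cC$, so it is zero. Hence $\phi_E$ is unipotent.

By naturality of $\phi$, the action of $\sigma^*$ on $\Ext^*(q^*E,q^*E')$ is given by $u \mapsto \phi_{E'} \circ u \circ \phi_E^{-1}$. This operator is unipotent and has finite order, so it is the identity. On the other hand,
\begin{equation*}
\Ext^*(q^*E,q^*E') \cong \Ext^*(E, E' \otimes q_*\cO_X) \cong \bigoplus_{k=0}^{m} \Ext^*(E,E'(-k)),
\end{equation*}
and $G$ acts on each summand with $k \neq 0$ through a nontrivial character.
\end{proof}

\subsection{End of the proof}
Lemma~\ref{lemma-vanishing} and Beilinson's decomposition $\Db(\bP^m) = \langle \cO, \dots, \cO(m) \rangle$ show that
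\begin{equation}\label{trivial-hom}
E^\vee \otimes E' \cong \Ext^*(E,E') \otimes \cO_{\bP^m} \qquad \text{for all } E, E' \in \cC_0 .
\end{equation}
In particular, for each point $y \in \bP^m$, restriction identifies the graded algebra $\Ext^*(E,E)$ with the endomorphism algebra of the graded vector space $E|_y$.

If $E$ is indecomposable, it follows that every fiber $E|_y$ is one-dimensional, so $E$ is a shift of a line bundle. By~\eqref{trivial-hom}, any two line bundles in $\cC_0$ are isomorphic. So Lemma~\ref{lemma-descent} gives $\cC = \langle \cL \rangle$ for a line bundle $\cL$ on $X$. The other component is $\cL^\perp$ or ${}^\perp\cL = \cL(1)^\perp$. Every admissible subcategory is a component of a two-term decomposition, so Theorem~\ref{main-theorem} follows. \qed


\section{Applications}
\label{section-applications}

\subsection{Phantoms and the Jordan--H\"older property}

\begin{proof}[Proof of Corollary~\textup{\ref{main-corollary}}]
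Put $n = \dim \HH_*(X) = \dim H^*(X,\bC)$, so that $n > 3$. By Theorem~\ref{main-theorem} and additivity, the Hochschild homology of a nonzero proper admissible subcategory has dimension $1$ or $n-1$, and in the first case the subcategory is generated by a line bundle. This proves (1) and (2).

A sum of at least two numbers from $\{1, n-1\}$ equals $n$ only if it is $1 + (n-1)$ or consists of $n$ ones. The second case would give a full exceptional collection of line bundles. This is impossible: among any three line bundles, two differ by $\cO_X(k)$ with $k \neq 1$ in the order of the collection, whereas $H^*(X,\cO_X(-k)) = 0$ only for $k = 1$. So the decomposition has two components, one of which is generated by a line bundle. This proves (3).
\end{proof}

\subsection{Families of hypersurfaces}
Together, the two theorems also apply to hypersurfaces that are not cyclic, as long as the decomposition can be followed to a cyclic one.

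\begin{corollary}\label{corollary-families}
Let $S$ be a connected variety with a morphism to $\bM^\circ$, and let $\Perf(\cX_S) = \langle \cA, \cB \rangle$ be an $S$-linear decomposition. Assume that on some fiber it is standard, or that some fiber is cyclic and has both components nonzero. Then the decomposition is standard on every fiber.
\end{corollary}

\begin{proof}
By Theorem~\ref{main-theorem} the second assumption implies the first. Each standard decomposition defines a section of $\cS \to \bM^\circ$. By Theorem~\ref{theorem-immersion} the image of this section is a whole connected component of $\cS$. The classifying morphism $S \to \cS$ meets this component, so it factors through it.
\end{proof}

In particular, the only nontrivial decompositions of the universal family over $\bM^\circ$ are the standard ones. If a nonstandard decomposition exists on some smooth hypersurface, then it extends without monodromy to a maximal $\GL(V)$-invariant open subset of $\bM^\circ$, and this subset contains no cyclic hypersurface. Extending Theorem~\ref{main-theorem} to all smooth hypersurfaces of index one is therefore equivalent to showing that their decompositions always survive specialization.


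\end{document}
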